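\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\Nm}{\mathsf N}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\CT}{\operatorname{CT}}
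\newcommand{\Temp}{\mathrm{Temp}}
\newcommand{\Hess}{\mathrm{Hess}}

\begin{document}

\title[Transfer for symmetric varieties of type $A$]{Transfer to the Kuznetsov formula for $\GL_{2n}/\Sp_{2n}$ and $E_6/F_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a $p$-adic field, we construct the transfer operator between the Kuznetsov formula of $\GL_n$ and the relative trace formulas of $\GL_{2n}/\Sp_{2n}$, for every $n$, and of $E_6/F_4$, for $n=3$. We give an integral formula for it, and we prove the relative character identities and the fundamental lemma for the full Hecke algebra. This extends Sakellaridis' rank one comparison to a family of spherical varieties of arbitrary rank.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Transfer in the relative Langlands program}

Let $X=G/H$ be a spherical variety over a local field. The conjectures of Sakellaridis and Venkatesh \cite{SV} describe the spectrum of $X$ in terms of a split group $G_X$. Sakellaridis has proposed to realise this description by comparing the relative trace formula of $X$ with the Kuznetsov formula of $G_X$. The local problem is to find a linear bijection
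\[
T:\cK_X\longrightarrow \cS(X/\!\!/H).
\]
Here $\cS(X/\!\!/H)$ consists of the push-forwards of Schwartz measures on $X$, and $\cK_X$ is an enlargement of the usual space of Kloosterman integrals of $G_X$. The operator should be given by a formula, match relative characters, and satisfy a fundamental lemma.

In \cite{S21}, Sakellaridis constructed $T$ for the affine homogeneous varieties of rank one and left higher rank open (see \S1.1 there). Relative character identities in rank one were obtained by Gan and Wan \cite{GW} for quadrics, and by Le and Wang \cite{LW} for $F_4/\mathrm{Spin}_9$. For the fundamental lemma in rank one, see \cite{Li}. In higher rank, the only work on this problem known to us is that announced by Sakellaridis and Wan \cite{SW}. It concerns the group $X=\GL_n$, for which we claim no priority.

We treat the following varieties, for which $G_X=\GL_n$, over any finite extension $F$ of $\mathbb Q_p$.
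\[
\begin{array}{c|c|c|c}
\text{case}&X&n&s_X\\ \hline
\mathrm{(A)}&(\GL_n\times\GL_n)/\GL_n&n\ge2&1\\
\mathrm{(C)}&\GL_{2n}/\Sp_{2n}&n\ge2&2\\
\mathrm{(F)}&GE_6/F_4&n=3&4
\end{array}
\]
For $n\geq 3$, up to centres and forms, these and $\GL_n/\mathrm O_n$ are all the symmetric varieties with restricted root system $A_{n-1}$. In each case $X/\!\!/H$ is the space of characteristic polynomials of degree $n$. Our results are as follows.

\begin{enumerate}
\item There is a space $\cK_X$, containing all the usual Kloosterman integrals, and a bijection $T:\cK_X\to\cS(X/\!\!/H)$. It pulls back the relative characters in the Plancherel formula of $X$ to the Bessel distributions of $\GL_n$ (Theorem \ref{main}).
\item With $s=s_X$, the operator is given by
\[
\langle T\kappa,\xi\rangle=\int_A\int_N\kappa(t)\,\xi(\ch(uwt))\,D(uwt)^{s-1}\,\psi^{-1}(u)\,\delta(t)\,du\,dt .
\]
Here $\ch$ is the characteristic polynomial, and $D(g)$ is the absolute value of $\det(e_n,e_ng,\dots,e_ng^{n-1})$ divided by $|\det g|^{(n-1)/2}$. The integral is stable for compactly supported data. On the enlarged space it is understood by analytic continuation in $s$ (Theorem \ref{formula}).
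\item The fundamental lemma holds for the full spherical Hecke algebra, with the $L$-value $L(s_X,\sigma\times\sigma^\vee)$ inserted on the Kuznetsov side (Theorem \ref{FL}).
\end{enumerate}

As in \cite{GW,LW}, the space $\cK_X$ is defined as the image of an explicit map, and not by asymptotic conditions. For $n=2$ we recover the operator of \cite{S21}. For $n=3$ the formula is a composition of three Fourier transforms with birational changes of variables and scalar factors. We prove no such factorisation for $n\ge4$.

\subsection{The method}

As in \cite{LW}, and before it \cite{GW}, we obtain both spaces of orbital integrals from one space of functions, by two maps $p$ and $q$. The character identity then follows from a spectral decomposition, and the formula from Fourier inversion. In \cite{LW} the common source is the Schr\"odinger model of the minimal representation of $E_7$.

In place of a dual pair, we use $\cS(\GL_n)\otimes\cS(F^n\smallsetminus0)$, whose second factor is the Schr\"odinger model of the minimal representations of $\GL_n$. Fixing the vector $e_n$ leaves $\cS(\GL_n)$ with a twisted action of the mirabolic subgroup. This is the local setting of the Jacquet--Zagier trace formula \cite{JZ}. The main new point is that the relative trace formula of $X$ is locally the Jacquet--Zagier formula at $s=s_X$ (Proposition \ref{reduction}).

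For $n=2$ this reduction is close to the twisted push-forwards in \cite{S21}, and Rankin--Selberg theory is used for the $\SL_2$ transfer in \cite{S22}. Our proof of the reduction is a $p$-adic analogue of the tridiagonalisation of random matrices \cite{DE}. In case (C), the constant term map that we use goes back to \cite{JR}, and the explicit Plancherel formula is due to Lapid and Offen \cite{LO}. The $L^2$-spectrum in case (F) was studied in \cite{GG}.

\subsection{Organization of this paper}
Section \ref{s2} collects facts on $\GL_n$ and on Jordan algebras. Section \ref{s3} defines $p$ and $q$ and reduces $X$ to $\GL_n$. Section \ref{s4} shows that $p$ and $q$ have the same kernel. The three results above are proved in Sections \ref{s5}, \ref{s6} and \ref{s7}.

\section{Preliminaries}\label{s2}

\subsection{The group $\GL_n$ and measures}
Let $\cO$, $\varpi$ and $q_F$ be the ring of integers, a uniformiser and the residue cardinality of $F$. Fix an additive character $\psi$ of conductor $\cO$, give $\cO$ volume $1$, and put $d^\times x=dx/|x|$. We write $\cS=C_c^\infty$ and
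\[
\zeta(s)=(1-q_F^{-s})^{-1},\qquad c_s=\prod_{i=1}^{n-1}\frac{\zeta(1)}{\zeta(is)} .
\]

Let $G'=\GL_n(F)$, with $dg=|\det g|^{-n}\prod dg_{ij}$. Let $AN$ be the upper triangular Borel subgroup, $\delta$ its modulus character and $w$ the antidiagonal permutation matrix. Let $K=\GL_n(\cO)$, with congruence subgroups $K_m$. Put $\psi(u)=\psi(\sum u_{i,i+1})$ for $u\in N$. Let $P$ be the stabiliser of the row vector $e_n$, so that $N\backslash P=N_{n-1}\backslash\GL_{n-1}$. We write $\phi^p(g)=\phi(p^{-1}gp)$, and call $\phi$ \emph{symmetric} if $\phi^k=\phi$ for all $k\in K\cap P$.

For $b\in(F^\times)^{n-1}$, let $a=a(b)\in A\cap P$ be given by $a_i/a_{i+1}=b_i$, and put $\psi_b(u)=\psi(aua^{-1})$. Then $\det a=\prod b_i^i$, and for right $K\cap P$-invariant $h$ we have
\begin{equation}\label{iwasawa}
\int_{N\backslash P}h(p)\,dp=c_1\int h(a)\,|\det a|\,\delta(a)^{-1}\,d^\times b .
\end{equation}

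Let $\cC(G')$ be the Harish-Chandra Schwartz space, $\Temp$ the tempered dual, and $\mu$ the Plancherel measure. The tempered representations with $K_m$-fixed vectors form a compact set. A compactly supported function $r$ on $\Temp$ which is smooth in the inducing parameters acts on $\cC(G')$ by $\sigma(r\cdot\Phi)=r(\sigma)\sigma(\Phi)$, continuously in $r$ \cite{Wa}.

The Bernstein centre $\cZ$ of $G'$ is an algebra of functions on $\Temp$, stable under complex conjugation. It separates points, because a generic representation is determined by its cuspidal support.

\subsection{Bessel distributions and Rankin--Selberg integrals}\label{RS}
Let $\sigma$ be an irreducible generic unitary representation, in its Whittaker model. For $\Re s\ge1$ put
\[
\langle W,W'\rangle_s=\int_{N\backslash P}W(p)\overline{W'(p)}\,|\det p|^{s-1}dp .
\]
The integral converges absolutely, and $\langle\,,\rangle_1$ is a $G'$-invariant inner product \cite{JS,Be}. Let $\Phi\in\cS(G')$, or $\Phi\in\cC(G')$ if $\sigma$ is tempered. Summing over an orthonormal basis of $(\ker\sigma(\Phi))^\perp$, we define
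\begin{align*}
\cJ_\sigma(\Phi)&=\sum_W(\sigma(\Phi)W)(1)\,\overline{W(1)},\\
R^s_\sigma(\Phi)&=\sum_W\langle\sigma(\Phi)W,W\rangle_s=\int_{N\backslash P}\cJ_\sigma(\Phi^p)\,|\det p|^{s-1}dp .
\end{align*}
Thus $\cJ_\sigma$ is the Bessel distribution and $R^1_\sigma$ is the character.

Every such $\sigma$ is induced from discrete series twisted by characters $|\det|^{t_i}$ with $|\Re t_i|<1/2$. For $\phi\in\cS(G')$, the functions $\cJ_\sigma(\phi)$ and $R^s_\sigma(\phi)$ extend holomorphically to this region of parameters, with a dual basis in place of $\overline W$. The last integral converges locally uniformly there. See \cite{JS} and \cite[Appendix A]{FLO}.

For $m\ge1$, let $\Gamma_m=a_mK_ma_m^{-1}$, where $a_m=a(\varpi^{-2m},\dots,\varpi^{-2m})$. Then $\Gamma_m=N_m\bar B_m$, where $N_m=N\cap\Gamma_m$ and $\bar B_m\subset K_m$ is lower triangular. The groups $N_m$ exhaust $N$. The formula $\psi_m(g)=\psi(\sum g_{i,i+1})$ defines a character of $\Gamma_m$. Put
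\[
\epsilon_m=\vol(\Gamma_m)^{-1}\psi_m^{-1}1_{\Gamma_m},\qquad
\Phi_m(g)=\int_{N_m}\Phi(ug)\psi(u)\,du .
\]
The next lemma is a form of the theory of Howe vectors \cite{Ba}; compare \cite{LM} for $s=1$.

\begin{lem}\label{howe}
Let $\sigma\in\Temp$ and $\Re s\ge 1$.
\begin{enumerate}
\item If $W$ is fixed by $\bar B_m$ and $W'$ by $\bar B_m\cap P$, then
\[\vol(N_m)\langle\sigma(\epsilon_m)W,W'\rangle_s=W(1)\overline{W'(1)}.\]
\item If $\Phi\in\cC(G')$ is left $\bar B_m$-invariant and right $\bar B_m\cap P$-invariant, then $R^s_\sigma(\Phi_m)=\cJ_\sigma(\Phi)$.
\item If $\Phi$ is $\bar B_m$-biinvariant, then $\Phi_m*\epsilon_m=\cJ_\bullet(\Phi)\cdot\epsilon_m$.
\end{enumerate}
\end{lem}

\begin{proof}
For any $W$, put $V(p)=(\sigma(\epsilon_m)W)(a_mpa_m^{-1})$. This function transforms by $\psi(\varpi^{-2m}\sum g_{i,i+1})$ under $N$ on the left and $K_m$ on the right. Suppose $V(h)\ne0$, with $h$ in the upper left $\GL_r$ and $r<n$. Compare the two transformation laws on the unipotent elements of $K_m$ in column $r+1$. This shows that the last row of $h$ is congruent to $e_r$ modulo $\varpi^m$. Hence $h\in N\,\GL_{r-1}(K_m\cap P)$.

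By induction on $r$, the restriction of $\sigma(\epsilon_m)W$ to $P$ is supported on $N(\bar B_m\cap P)$, and is determined by its value at $1$. In particular $\sigma(\epsilon_m)$ has rank at most one. If $W$ is fixed by $\bar B_m$, that value is $W(1)$.

For $j\le i<n$, the $(i,j)$ entry of $\bar B_m\cap P$ ranges over a coset of $\varpi^{m+2m(i-j)}\cO$, and the $(j,i+1)$ entry of $N_m$ ranges over the inverse ideal. So the two groups have inverse volumes, which gives (1). Part (2) follows because $\Phi_m=\vol(N_m)\,\epsilon_m*\Phi$. In (3), the operator $\sigma(\Phi_m*\epsilon_m)$ is a multiple of $\sigma(\epsilon_m)$, and its trace is $\cJ_\sigma(\Phi)$ by (2).
\end{proof}

Under the hypothesis of (2), the Plancherel formula gives
\begin{equation}\label{WP}
\int\cJ_\sigma(\Phi)\,d\mu(\sigma)=\Phi_m(1)=\int_N\Phi(u)\psi(u)\,du ,
\end{equation}
where the second equality is obtained by letting $m\to\infty$. Together with \eqref{iwasawa}, this shows that for symmetric $\phi\in\cS(G')$,
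\begin{equation}\label{total}
\int R^s_\sigma(\phi)\,d\mu(\sigma)=c_1\int_{F^{n-1}}\prod_i|b_i|^{is-1}\int_N\phi(u)\psi_b(u)\,du\,db .
\end{equation}

\subsection{Kloosterman integrals}
For $\Phi\in\cC(G')$, consider the generalised function
\[
\cI\Phi(g)=\lim_m\int_{N\times N_m}\Phi(u_1gu_2)\psi(u_1u_2)\,du_1du_2 .
\]
The use of depth in the following proof is borrowed from \cite{AGS}.

\begin{lem}\label{kloos}
The limit exists, and for $\phi\in\cS(G')$ we have
\begin{equation}\label{pair}
\int_{G'}\cI\Phi\cdot\bar\phi=\int\cJ_\sigma(\Phi)\overline{\cJ_\sigma(\phi)}\,d\mu(\sigma).
\end{equation}
On the open Bruhat cell $\cI\Phi$ is a locally constant function, uniformly so when $\cJ_\bullet(\Phi)$ has support in a fixed compact set. The function $\kappa_\Phi(t)=\cI\Phi(wt)$ on $A$ vanishes if and only if $\cJ_\sigma(\Phi)=0$ for all $\sigma\in\Temp$.
\end{lem}

\begin{proof}
Define $v_\Phi\in\sigma$ by $(\sigma(\Phi)W)(1)=\langle W,v_\Phi\rangle_1$, so that $\cJ_\sigma(\Phi)=\overline{v_\Phi(1)}$. By \eqref{WP}, for large $m$ the $m$-th term paired with $\bar\phi$ is $\vol(N_m)\int\langle\sigma(\epsilon_m)v_\phi,v_\Phi\rangle_1\,d\mu$. Lemma \ref{howe}(1) gives \eqref{pair}. In particular $\cI\Phi$ transforms by $\psi^{-1}$ under $N$ on both sides.

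Let $\chi$ be a character of $K_m/K_{m+1}$ defined by a nonzero diagonal matrix over the residue field. An irreducible representation containing $\chi$ has depth $m$ \cite{MP}. By \eqref{pair}, for large $m$ the distribution $\cI\Phi$ therefore kills all left translates of $\chi1_{K_m}$.

Suppose that $\cI\Phi$ vanishes on all Bruhat cells of dimension greater than that of $C=Nw'AN$. It then restricts to a distribution on $C$, which by equivariance is given by a distribution $\theta$ on $A$. For $g=w't$, the Iwahori factorisation gives
\[
gK_m\cap C=\bigl(N\cap g(\bar N\cap K_m)g^{-1}\bigr)\,g\,(A\cap K_m)(N\cap K_m),
\]
where $\bar N$ is opposite to $N$. For $m$ large, locally uniformly in $t$, both $\psi$ and $\chi$ are trivial on the unipotent factors. Hence $\theta$ kills every nontrivial character of $(A\cap K_m)/(A\cap K_{m+1})$ placed on $t(A\cap K_m)$. Thus $\theta$ is a locally constant function.

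If $w'\ne w$, some simple root $\alpha$ has $w'\alpha>0$. Equivariance under its root group confines the support of $\theta$ to $\ker\alpha$, so $\theta=0$. It follows that $\kappa_\Phi=0$ if and only if $\cI\Phi=0$.

Finally, $\cJ_\sigma(1_{K_m})>0$ on any given compact subset of $\Temp$ when $m$ is large. Taking $\phi=z1_{K_m}$ with $z\in\cZ$ in \eqref{pair} and applying the Stone--Weierstrass theorem gives the last assertion.
\end{proof}

Put $\cK=\{\kappa_\Phi:\Phi\in\cC(G')\}$ and $\cK_c=\{\kappa_\phi:\phi\in\cS(G')\}$. The latter is the usual space of Kloosterman integrals. By the lemma, each $\cJ_\sigma$ is a functional on $\cK$.

\subsection{Jordan algebras}\label{jordan}
Each of our varieties is the set of invertible elements of a split Jordan algebra $J$ of degree $n$, with norm $\Nm$ and unit $e$; see \cite[Chapter IX]{KMRT}. The group $G=G(F)$ acts on $J$ by norm similitudes and is transitive on $X=X(F)$, and $H$ is the stabiliser of $e$. We use the following models and cocharacters $\tau$ of $H$.

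\begin{itemize}
\item[(A)] $J=M_n$, and $\tau$ is trivial.
\item[(C)] $J$ consists of the self-adjoint operators $\left(\begin{smallmatrix}x&y\\ z&x^t\end{smallmatrix}\right)$ on the symplectic space $F^{2n}$, where $y,z$ are alternating. The norm is the Pfaffian, $g\in G$ acts by $v\mapsto gvg^*$, and $\tau(t)=\diag(t^{-1}1_n,t1_n)$.
\item[(F)] $J=M_3^{\oplus3}$ is the first Tits construction, with $\Nm(x,y,z)=\det x+\det y+\det z-\tr(xyz)$ and $e=(1,0,0)$. We take $\tau(t)(x,y,z)=(x,yc^{-1},cz)$ with $c=\diag(t,t,t^{-2})$.
\end{itemize}

The lattice $J(\cO)$ is self-dual for the trace form $\langle\,,\rangle$, and we use it to normalise measures. Write $K_G=G(\cO)$ and $K_H=H(\cO)$.

The weights of $\tau$ give $J=J^-\oplus M_n\oplus J^+$. The orthogonal complement of $J^+$ is the subalgebra $M_n\oplus J^+$, in which $J^+$ is an ideal. We have $\Nm(g+y)=\det g$ for $g\in M_n$ and $y\in J^+$. With $d=(s_X-1)(n-1)/2$, we have $\dim J^+=nd$, and $d^\times x=|\Nm(x)|^{-n-2d}dx$ is the invariant measure on $X$.

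Let $\mathfrak c$ be the space of monic polynomials of degree $n$ with nonzero constant term. Define $\ch:X\to\mathfrak c$ by $\ch(x)=\Nm(\lambda e-x)$, and put
\[
f^\natural=\ch_*(f\,d^\times x),\qquad \cS(X/\!\!/H)=\{f^\natural:f\in\cS(X)\}.
\]
We also have the surjective constant term map
\[
\CT:\cS(X)\to\cS(G'),\qquad \CT f(g)=|\det g|^{-d}\int_{J^+}f(g+y)\,dy .
\]

Let $Q=MU$ be the parabolic subgroup of $G$ defined by $\tau$. The group $M$ acts on $M_n$ through the maps $x\mapsto g_1xg_2^{-1}$, and all of these occur. In case (F) they are induced by
\[
(x,y,z)\mapsto(g_1xg_2^{-1},\ g_2yc^{-1},\ \nu czg_1^{-1}),
\]
where $\nu=\det(g_1g_2^{-1})$ and $c$ is diagonal with $\det c=\nu^{-1}\det g_2$. Likewise $K_H\cap M$ induces all conjugations by $K$. For irreducible $\sigma$, the map $f\mapsto\sigma(\CT f)$ gives, by Frobenius reciprocity, a $G$-map
\[
\cS(X)\longrightarrow I(\sigma).
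\]
Here $I(\sigma)$ is induced from $Q$, from the twist of $\sigma\boxtimes\sigma^\vee$ by a fixed positive character. In case (C), the element $\diag(g_1,g_2)$ sends $(x,z)$ to $(g_1xg_2^t,g_2zg_2^t)$. Comparing the resulting factor $|\det g_2/\det g_1|^{(n-1)/2}$ with $\delta_Q^{1/2}$ gives $I(\sigma)=\sigma|\det|^{-1/2}\times\sigma|\det|^{1/2}$.

The nonzero weights of the diagonal torus of $H$ on $J$ are the short roots, each with multiplicity one. The zero weight space is the diagonal $\mathfrak a$ of $M_n$. Order the roots so that the positive weight spaces add up to $L=\mathrm{Lie}(N)\oplus J^+$. The short simple roots are then the weights $\beta_i$ of the matrices $E_{i,i+1}$. We use the following coordinates.
\begin{itemize}
\item In cases (A) and (C), $\beta_i=\varepsilon_{i+1}-\varepsilon_i$. The weights of $L$ are $\varepsilon_i-\varepsilon_j$, respectively $\varepsilon_i\pm\varepsilon_j$, with $i>j$. Let $H_i$ be the subgroup $\GL_i$, respectively $\Sp_{2i}$, attached to $\varepsilon_1,\dots,\varepsilon_i$.
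\item In case (F), the weights of $L$ are $\varepsilon_1,\dots,\varepsilon_4$ and $\frac12(1,\pm1,\pm1,\pm1)$. We have $\beta_1=\frac12(1,-1,-1,-1)$ and $\beta_2=\varepsilon_4$.
\end{itemize}

\section{Reduction to $\GL_n$}\label{s3}

Let $\Hess\subset M_n$ be the space of matrices with $x_{ij}=0$ for $i>j+1$, and write $b_i=x_{i+1,i}$.

\begin{lem}\label{hess}
Let $s=s_X$. For a $K_H$-invariant integrable function $h$ on $J$,
\[
\int_Jh(x)\,dx=c_s\int_{\Hess\oplus J^+}h(x)\prod_{i=1}^{n-1}|b_i|^{is-1}\,dx .
\]
In case {\rm(A)}, invariance under $\GL_{n-1}(\cO)$ suffices.
\end{lem}

\begin{proof}
Suppose that a subgroup of $\GL_r(\cO)$ is transitive on primitive vectors. The integral over $F^r$ of an invariant function is then a constant times its integral over a coordinate line against $|b|^{r-1}db$. We apply this repeatedly, each time after integrating over a stable complement of $F^r$.

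In cases (A) and (C), let $V_i$ be the sum of $\Hess\oplus J^+$ and the weight spaces involving only $\varepsilon_1,\dots,\varepsilon_{i+1}$. Then $V_{n-1}=J$ and $V_0=\Hess\oplus J^+$. The group $H_i$ preserves $V_i$ and fixes $E_{j+1,j}$ for $j>i$. The negative weights whose largest index is $i+1$ span its standard module, of dimension $is$. Reducing this module to the line $FE_{i+1,i}$ replaces $V_i$ by $V_{i-1}$ and introduces $|b_i|^{is-1}$.

In case (F) there are three steps.
\begin{enumerate}
\item The roots orthogonal to $\varepsilon_1+\varepsilon_4$ define a subgroup $\Sp_6$. Its standard module is spanned by the weights $-\varepsilon_1$, $-\varepsilon_4$ and $\frac12(-1,\pm1,\pm1,-1)$. Reduce this module to the weight $-\beta_2$. This introduces $|b_2|^5$.
\item The roots in the span of $\varepsilon_2,\varepsilon_3$ define a subgroup $\mathrm{Spin}_5=\Sp_4$. It preserves the remaining space and fixes $b_2$. Its standard module is spanned by the weights $\frac12(-1,\pm1,\pm1,1)$. Reduce this module to the weight $-\beta_1$. This introduces $|b_1|^3$.
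\item The negative weights which remain are $-\beta_1,-\varepsilon_2,-\varepsilon_3,-\varepsilon_4$. The roots $\varepsilon_i-\varepsilon_j$ with $i,j\ge2$ define a subgroup $\SL_3$. It preserves $\mathfrak a\oplus L$, fixes $b_1$, and acts on the span $F^3$ of the last three weights by a standard representation. Averaging over $\SL_3(\cO)$ turns $|b_2|^5$ into a constant times $\|\cdot\|^5$. Reducing to the weight $-\beta_2$ then gives $|b_2|^7$.
\end{enumerate}
In all cases the constant is found by taking $h=1_{J(\cO)}$.
\end{proof}

For $g\in M_n$ put $\Delta(g)=\det(e_n,e_ng,\dots,e_ng^{n-1})$, and for $g\in G'$ put $D(g)=|\Delta(g)||\det g|^{-(n-1)/2}$. We have
\[
\Delta(p^{-1}gp)=\Delta(g)\det p\quad(p\in P),\qquad |\Delta|=\prod|b_i|^i\ \text{ on }\Hess .
\]

\begin{definition}
For $\phi\in\cS(G')$ and $\Re s\ge1$, put
\[
p_s(\phi)=\int_{N\backslash P}\kappa_{\phi^p}\,|\det p|^{s-1}dp,\qquad
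q_s(\phi)=\ch_*\bigl(D^{s-1}\phi\,dg\bigr).
\]
\end{definition}

By Lemma \ref{kloos} and \S\ref{RS}, the first integral converges pointwise on $A$, and it equals $\kappa_\Phi$ for any $\Phi\in\cC(G')$ with $\cJ_\bullet(\Phi)=R^s_\bullet(\phi)$. Such a $\Phi$ is obtained by applying the multiplier $R^s_\bullet(\phi)/\cJ_\bullet(1_{K_m})$ to $1_{K_m}$, with $m$ large. Thus
\begin{equation}\label{ps}
p_s(\phi)\in\cK,\qquad \cJ_\sigma(p_s(\phi))=R^s_\sigma(\phi).
\end{equation}
Neither map changes when $\phi$ is made symmetric by averaging. For symmetric $\phi$ and locally constant $\xi$, case (A) of Lemma \ref{hess} gives
\begin{equation}\label{qs}
\langle q_s(\phi),\xi\rangle=c_1\int_{\Hess}\phi(x)\,\xi(\ch x)\,|\det x|^{-n-(s-1)(n-1)/2}\prod_i|b_i|^{is-1}dx .
\end{equation}
In particular $q_s(\phi)$ is holomorphic for $\Re s>0$.

For $f\in\cS(X)$, let $f^{K_H}$ be its average over $K_H$. With $s=s_X$, define the symmetric function
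\[
\rho(f)=\frac{c_s}{c_1}\CT(f^{K_H})\in\cS(G').
\]

\begin{prop}\label{reduction}
For $s=s_X$ and $f\in\cS(X)$, we have
\[
f^\natural=q_s(\rho f),\qquad f(e)=\int R^s_\sigma(\rho f)\,d\mu(\sigma).
\]
\end{prop}

\begin{proof}
We may assume that $f$ is $K_H$-invariant. For the first identity, apply Lemma \ref{hess} to $f\cdot(\xi\circ\ch)\cdot|\Nm|^{-n-2d}$, integrate over $J^+$, and compare with \eqref{qs}.

For the second, apply Lemma \ref{hess} to the Fourier transform of $x\mapsto f(e+x)$ on $J$. Since $(\mathfrak a\oplus L)^\perp=L$, Fourier inversion gives
\[
f(e)=c_s\int\prod_i|b_i|^{is-1}\int_Lf(e+l)\,\psi\Bigl(\sum b_il_{i,i+1}\Bigr)dl\,db .
\]
The inner integral is $\int_N\CT f(u)\psi_b(u)\,du$. Now compare with \eqref{total}.
\end{proof}

\section{Density of orbital integrals}\label{s4}

\begin{thm}\label{density}
Let $s\ge1$ be real and $\phi\in\cS(G')$. Then $q_s(\phi)=0$ if and only if $R^s_\sigma(\phi)=0$ for all $\sigma\in\Temp$. Equivalently, $\ker q_s=\ker p_s$.
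\end{thm}

For $s=1$ this says that the regular orbital integrals of $\phi$ vanish if and only if its tempered characters do, which is \cite[Theorem 0]{Ka}. For $s>1$ we follow Kazhdan's global strategy, using the trace formula of \cite{JZ}.

\begin{proof}
Assume $s>1$.

\emph{Step 1: orbital integrals.} For $c\in\mathfrak c$, let $\gamma_c$ be the companion matrix with cyclic vector $e_n$. The map $(p,c)\mapsto p^{-1}\gamma_cp$ is an isomorphism from $P\times\mathfrak c$ onto $\{\Delta\ne0\}$. Hence $q_s(\phi)$ is a fixed positive smooth density times
\[
O_c(\phi)=\int_P\phi(p^{-1}\gamma_cp)\,|\det p|^{s-1}dp ,
\]
where $dp$ is a right Haar measure. The function $O_c(\phi)$ is continuous on separable $c$, because $\ch$ is submersive there and $D^{s-1}\phi$ is continuous.

\emph{Step 2: an auxiliary place.} Choose a number field $k$ with $k_{v_0}=F$, and another finite place $v_1$. In this step all local notation refers to $v_1$. Let $I^+$ be the pro-unipotent Iwahori subgroup, and put
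\[
\Pi=\sum E_{i,i+1}+\varpi E_{n1},\qquad \phi_1(g)=\psi(\varpi^{-1}\tr g)\,1_{\Pi^{-1}I^+}(g).
\]
The function $x\mapsto\phi_1(\Pi^{-1}x)$ is an affine generic character of $I^+$, normalised by $\Pi$. An irreducible representation containing such a character is supercuspidal and contains it once \cite{KL}. We obtain three facts.
\begin{itemize}
\item The function $\phi_1$ is a cusp form. If $\pi$ is unitary and $\pi(\phi_1)\ne0$, then $\pi(\phi_1)$ is a multiple of an orthogonal projection of rank one, so $R^s_\pi(\phi_1)\ne0$.
\item Elements in the support of $\phi_1$ have irreducible characteristic polynomial, since their eigenvalues have valuation $-1/n$.
\item We have $q_s(\phi_1)\ne0$, since the phase of $\phi_1$ is a function of $\ch g$.
\end{itemize}

\emph{Step 3: the trace formula.} Let $\phi'$ be a test function away from $v_0$ and $v_1$. Let $\mathbf K(x,y)$ be the kernel of $\phi\otimes\phi_1\otimes\phi'$ on $\GL_n(k)\mathbb R_{>0}\backslash\GL_n(\mathbb A)$. It is a sum of cuspidal kernels $\mathbf K_\pi$, and $\sum_\pi|\mathbf K_\pi(x,x)|$ is rapidly decreasing. Only regular elliptic elements contribute to its geometric expansion on the diagonal. The sum of the absolute values of these contributions therefore has compact support.

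Integrate $\mathbf K(p,p)|\det p|^{s-1}$ over $P(k)\backslash P(\mathbb A)$. Both expansions converge absolutely, because the mirabolic Eisenstein series does so for $s>1$. The group $P(k)$ acts simply transitively on the matrices with a given irreducible characteristic polynomial. Using the Rankin--Selberg unfolding \cite{JS} on the spectral side, we get
\begin{equation}\label{JZ}
\sum_{c\in\mathfrak c(k)\text{ irreducible}}O_c(\phi)\,O_c(\phi_1)\,O'_c(\phi')
=\sum_\pi R^s_{\pi_{v_0}}(\phi)\,R^s_{\pi_{v_1}}(\phi_1)\,R'_\pi(\phi').
\end{equation}
Here $O'_c$ is the orbital integral at the other places, integrated also over $\mathbb R_{>0}$. The distribution $R'_\pi$ is nonzero, because it is formed from a positive definite Hermitian form. Unramified Hecke operators act on it by their eigenvalues on $\pi$. A change of local additive character only multiplies $R^s_\sigma$ by a positive constant.

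Let $\Sigma$ be the set of components $\pi_{v_0}$ of those $\pi$ with $\pi_{v_1}(\phi_1)\ne0$. We claim that
\begin{equation}\label{Sigma}
q_s(\phi)=0\iff R^s_\sigma(\phi)=0\ \text{ for all }\sigma\in\Sigma .
\end{equation}
If $q_s(\phi)=0$, both sides of \eqref{JZ} vanish for every $\phi'$. Separation by Hecke eigenvalues and strong multiplicity one show that each term on the right vanishes. This proves one implication.

If $q_s(\phi)\ne0$, weak approximation gives $c\in\mathfrak c(k)$ with $O_c(\phi)O_c(\phi_1)\ne0$. Choose $\phi'\ge0$ positive at $\gamma_c$, with archimedean support so small that no other polynomial contributes. The left side of \eqref{JZ} is then nonzero. This proves the other implication.

\emph{Step 4: the distribution \eqref{total} factors through $q_s$.} Let $\phi$ be symmetric. In \eqref{qs} take
\[
\xi(\ch x)=\psi\bigl(r\tr((x-1)^2)\bigr)=\psi\Bigl(r\sum(x_{ii}-1)^2+2r\sum b_ix_{i,i+1}\Bigr),
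\]
and substitute $b/2r$ for $b$. Integration over the $x_{i,i+1}$ confines $b$ to a compact set independent of $r$. For $|r|$ large we may therefore set the subdiagonal equal to $0$ in $\phi$ and in $|\det x|$. For $|r|$ large, the Gaussian integral over the $x_{ii}$ is a nonzero constant times evaluation at $x_{ii}=1$. Hence $\langle q_s(\phi),\xi\rangle$ is a nonzero multiple of \eqref{total}.

\emph{Step 5: conclusion.} If $R^s_\bullet(\phi)$ vanishes on $\Temp$, it vanishes on all generic unitary representations by analytic continuation. So $q_s(\phi)=0$ by \eqref{Sigma}.

Conversely, suppose $q_s(\phi)=0$. By \eqref{Sigma}, $q_s(z\phi)=0$ for every $z\in\cZ$. By Step 4, $\int z(\sigma)R^s_\sigma(\phi)\,d\mu=0$ for every $z$. Hence $R^s_\bullet(\phi)$ vanishes on $\Temp$. The statement about kernels follows from \eqref{ps} and Lemma \ref{kloos}.
\end{proof}

\section{Relative character identity}\label{s5}

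Throughout this section $s=s_X$. For $\sigma\in\Temp$ and $f\in\cS(X)$, put
\[
\cB_\sigma(f)=R^s_\sigma(\rho f).
\]

\subsection{The Plancherel formula}
Let $\cA$ be the set of $z\in\cZ$ for which there are mutually adjoint $G$-endomorphisms $z_X,\bar z_X$ of $\cS(X)$ with $\CT\circ z_X=z\circ\CT$ and $\CT\circ\bar z_X=\bar z\circ\CT$. This is a unital subalgebra, stable under conjugation. For $z\in\cA$ we have $\cB_\sigma(z_Xf)=z(\sigma)\cB_\sigma(f)$.

\begin{lem}\label{sep}
The algebra $\cA$ separates the points of $\Temp$.
\end{lem}

\begin{proof}
In case (A), $\cA=\cZ$. In case (C) we use the Bernstein centre of $G$, which acts on $I(\sigma)$ by regular functions of $\sigma$. For tempered $\sigma$, the cuspidal support of $I(\sigma)$ is its own Hermitian dual, so adjoint elements act by conjugate scalars. This cuspidal support determines that of $\sigma$.

In case (F) we use the Fourier transform on $J$. Inversion maps $g+J^+$ bijectively onto $g^{-1}+J^+$. Its Jacobian is a nowhere vanishing regular function on $\GL_n\times J^+$, homogeneous of degree $-2nd$, so it equals $\pm(\det g)^{-2d}$. Hence $\CT$ commutes with the involution $\iota f(x)=\overline{f(x^{-1})}$.

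For $\eta\in\cS(F^\times)$ put
\[
\mathcal F_\eta f(x)=\int_Xf(y)\,\psi(\langle y,x^{-1}\rangle)\,\eta\bigl(\Nm(y)/\Nm(x)\bigr)\,d^\times y .
\]
The kernel is $G$-invariant, since $\langle y,x^{-1}\rangle=\partial_y\log\Nm(x)$. The operator preserves $\cS(X)$, since the Fourier transform preserves $\cS(J)$. Its adjoint is $\iota\mathcal F_\eta\iota$. The Jacobian above and Fourier inversion along $J^+$ give
\[
\CT(\mathcal F_\eta f)(g)=\int_{G'}\CT f(y)\,\psi(\tr yg^{-1})\,\eta(\det yg^{-1})\,|\det yg^{-1}|^{-d}\,dy .
\]
The right side is an endomorphism of $\cS(G')$ commuting with left and right translations, applied to $\CT f$. It thus defines an element of $\cA$.

By the Godement--Jacquet functional equation \cite{GJ}, the values of these elements at $\sigma$ are the Mellin coefficients of the $\gamma$-factors of the twists of $\sigma$ by characters. The algebra $\cA$ also contains the central translations. These $\gamma$-factors and the central character determine a generic representation of $\GL_3(F)$ \cite[\S7.5]{JPSS}.
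\end{proof}

\begin{prop}\label{planch}
The $\cB_\sigma$ are the unique functionals which are continuous in $\sigma$, factor through the image of $\cS(X)$ in $I(\sigma)$, and satisfy $f(e)=\int\cB_\sigma(f)\,d\mu(\sigma)$. They are $H$-invariant. The forms
\[
(f,f')_\sigma=\int_{G/H}\cB_\sigma(g^{-1}f)\,\overline{f'(ge)}\,dg
\]
are positive semidefinite, and $\langle f,f'\rangle_{L^2(X)}=\int(f,f')_\sigma\,d\mu(\sigma)$.
\end{prop}

\begin{proof}
The $\cB_\sigma$ have the first three properties, by their definition and Proposition \ref{reduction}. Any family with these properties satisfies
\[
(z_Xf)(e)=\int z(\sigma)\cB_\sigma(f)\,d\mu(\sigma)\qquad(z\in\cA).
\]
By Lemma \ref{sep} and the Stone--Weierstrass theorem, this determines the family. The left side is $H$-invariant in $f$, hence so is $\cB_\sigma$. Translating and integrating against $\bar f'$ gives $\langle z_Xf,f'\rangle=\int z(\sigma)(f,f')_\sigma\,d\mu$. Thus $\int|z(\sigma)|^2(f,f)_\sigma\,d\mu=\|z_Xf\|^2\ge0$ for all $z\in\cA$, which gives positivity.
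\end{proof}

So the $\cB_\sigma$ are the relative characters in the Plancherel formula of $X$.

\subsection{The degenerate Whittaker functional}
Put $\psi(l)=\psi(\sum l_{i,i+1})$ for $l\in L$. By \eqref{WP},
\begin{equation}\label{Lambda}
\Lambda(f):=\int_Lf(e+l)\psi(l)\,dl=\int\cJ_\sigma(\CT f)\,d\mu(\sigma).
\end{equation}

\begin{lem}\label{stable}
For each compact open subgroup $K'\subset G$, there is a compactly supported measure $\omega$ on $G$ such that $\Lambda(f)=(\omega*f)(e)$ for all $K'$-invariant $f\in\cS(X)$.
\end{lem}

\begin{proof}
Decompose $L=Y_1\oplus Y_2\oplus\cdots$ as follows. In cases (A) and (C), $Y_j$ is spanned by the positive weights with largest index $n+1-j$. In case (F), the weights are
\[
Y_1:\ \varepsilon_1,\ \varepsilon_4,\ \tfrac12(1,\pm1,\pm1,1);\qquad
Y_2:\ \tfrac12(1,\pm1,\pm1,-1);\qquad Y_3:\ \varepsilon_2,\ \varepsilon_3 .
\]
Put $L_j=Y_1\oplus\dots\oplus Y_j$, and define $\Lambda_j$ like $\Lambda$, with $L_j$ in place of $L$.

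We first show that in $\Lambda_j(f)$ the component $y\in Y_j$ may be restricted to a ball $\Omega$ depending only on $K'$. Except for $Y_3$ in case (F), the space $Y_j$ is the standard module of one of the groups $H_{n-j}$, $\Sp_6$, $\Sp_4$ in the proof of Lemma \ref{hess}. That group preserves $L_{j-1}$ and $\psi|_{L_{j-1}}$. So the integral over $L_{j-1}$, as a function of $y$, is invariant under a fixed congruence subgroup. It is therefore constant on balls of radius a fixed multiple of $\|y\|$. As $\psi$ is nontrivial on $Y_j$, large $y$ contribute nothing.

For $Y_3$ in case (F), use the root groups of $\varepsilon_4-\varepsilon_2$ and $\varepsilon_4-\varepsilon_3$ inside $K'$. They preserve $L$, fix $y$ and the $\beta_1$-coordinate, and add multiples of the coordinates of $y$ to the $\beta_2$-coordinate. Again large $y$ contribute nothing.

Next, let $u_y\in G$ be the exponential of Jordan multiplication by $y\in Y_j$. Inspection of weights gives $y\circ y=0$ and $y\circ L_{j-1}\subset L_{j-1}$, and no simple root is a weight of $y\circ L_{j-1}$. So $u_y(e+l)=e+y+u_yl$, where $u_y$ preserves $L_{j-1}$, its measure and its character. Therefore
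\[
\Lambda_j(f)=\Lambda_{j-1}(f_1),\qquad f_1(x)=\int_\Omega f(u_yx)\psi(y)\,dy .
\]
The function $f_1$ is invariant under an open subgroup depending only on $K'$. Since $\Lambda_0$ is evaluation at $e$, the lemma follows by induction.
\end{proof}

\subsection{The transfer}
Put $\cK_X=p_s(\rho(\cS(X)))\subset\cK$.

\begin{thm}\label{main}
The rule $p_s(\rho f)\mapsto f^\natural$ defines a linear bijection
\[
T:\cK_X\longrightarrow\cS(X/\!\!/H).
\]
The relative characters $\cB_\sigma$ factor through $\cS(X/\!\!/H)$ and separate its elements, and
\[
\cB_\sigma\circ T=\cJ_\sigma\qquad\text{for all }\sigma\in\Temp .
\]
Moreover $\cK_X$ contains $\cK_c$, and $T(p_s\phi)=q_s(\phi)$ whenever $p_s(\phi)\in\cK_X$.
\end{thm}

\begin{proof}
By Proposition \ref{reduction}, Theorem \ref{density} and \eqref{ps}, the conditions $f^\natural=0$, $\cB_\bullet(f)=0$ and $p_s(\rho f)=0$ are equivalent, and $\cJ_\sigma(p_s(\rho f))=\cB_\sigma(f)$. Together with $\ker p_s=\ker q_s$, this proves everything except the inclusion.

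Let $\phi\in\cS(G')$ and choose $f$ with $\CT f=\phi$. Let $\omega$ be as in Lemma \ref{stable}, for a group $K'$ fixing $f$. For $z\in\cA$, the function $z_Xf$ is also fixed by $K'$. By \eqref{Lambda},
\[
\int z(\sigma)\cJ_\sigma(\phi)\,d\mu=\Lambda(z_Xf)=\bigl(z_X(\omega*f)\bigr)(e)=\int z(\sigma)\cB_\sigma(\omega*f)\,d\mu .
\]
Lemma \ref{sep} gives $\cJ_\bullet(\phi)=\cB_\bullet(\omega*f)$. Hence $\kappa_\phi=p_s(\rho(\omega*f))\in\cK_X$.
\end{proof}

\section{Transfer formula}\label{s6}

For $\kappa=\kappa_\Phi$ and $\xi\in\cS(\mathfrak c)$, consider
\begin{equation}\label{Ts}
\langle T_s\kappa,\xi\rangle=\lim_m\int_{N_m}\int_{G'}\Phi(ug)\,\xi(\ch g)\,D(g)^{s-1}\,\psi(u)\,dg\,du .
\end{equation}

\begin{thm}\label{formula}
\begin{enumerate}
\item Let $\Phi\in\cS(G')$ and $s=s_X$. The sequence \eqref{Ts} is eventually constant, and $T\kappa=T_s\kappa$. If $\kappa\in\cS(A)$, then for all large $m$,
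\begin{equation}\label{kernel}
\langle T\kappa,\xi\rangle=\int_A\int_{N_m}\kappa(t)\,\xi(\ch(uwt))\,D(uwt)^{s-1}\,\psi^{-1}(u)\,\delta(t)\,du\,dt .
\end{equation}
\item Let $\kappa\in\cK_X$ be arbitrary, and choose any $\phi$ with $\kappa=p_{s_X}(\phi)$. For $\Re s=1$, and any $\Phi\in\cC(G')$ representing $p_s(\phi)$, the integrals in \eqref{Ts} converge absolutely and the sequence is eventually constant. The limit $T_sp_s(\phi)$ is independent of $\Phi$. It extends holomorphically to $\Re s>0$, and its value at $s=s_X$ is $T\kappa$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) The $m$-th term is $\langle q_s(\Phi_m),\xi\rangle$. For large $m$, Lemma \ref{howe}(2) gives $p_s(\Phi_m)=\kappa$, so $q_s(\Phi_m)=T\kappa$.

For $\kappa\in\cS(A)$, take $\Phi(u_1wtu_2)=\kappa(t)\alpha(u_1)\alpha(u_2)$, where $\alpha\in\cS(N)$ and $\int\alpha\psi=1$. Then for large $m$,
\[
\Phi_m(u_1wtu_2)=\kappa(t)\,\psi^{-1}(u_1)1_{N_m}(u_1)\,\alpha(u_2).
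\]
We have $dg=\delta(t)\,du_1\,dt\,du_2$, and $D$ and $\ch$ are invariant under conjugation by $N$. The substitution $u=u_2u_1$ gives \eqref{kernel}.

(2) By \eqref{qs} and Theorem \ref{main}, it suffices to prove that $T_sp_s(\phi)=q_s(\phi)$ for $\Re s=1$. Let $\Xi$ be Harish-Chandra's spherical function and $\varsigma\geq1$ a logarithmic norm on $G'$. We use his estimates
\[
\int_{G'}|\xi(\ch g)|\,\Xi(g)\varsigma(g)^{-j}dg<\infty,\qquad
\int_N\Xi\,\varsigma^{-j}<\infty,\qquad \vol(KxK)^{-1}\ll\Xi(x)^2,
\]
valid for large $j$; see \cite[\S1.8]{BP} and \cite[\S II]{Wa}. By the first,
\[
\ell(\Phi)=\int_{G'}\Phi(g)\,\xi(\ch g)\,D(g)^{s-1}dg
\]
is a continuous functional on $\cC(G')$. It satisfies $\ell(\Phi^p)=|\det p|^{1-s}\ell(\Phi)$. For $\bar B_m$-biinvariant $\Phi$, invariance under conjugation by $N$ and Lemma \ref{howe}(3) give
\begin{equation}\label{ell}
\ell(\Phi_m)=\ell(\Phi_m*\epsilon_m)=\ell(\cJ_\bullet(\Phi)\cdot\epsilon_m).
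\end{equation}
So for large $m$, the $m$-th term of \eqref{Ts} depends only on $\kappa_\Phi$.

We may assume that $\phi$ is symmetric and $K_{m_0}$-biinvariant. Then $\cJ_\sigma(\phi^a)=0$ unless $b$ lies in $\mathfrak B=\{|b_i|\le q_F^{m_0}\text{ for all }i\}$. Take $m$ so large that $\bar B_m\subset aK_{m_0}a^{-1}$ for all $b\in\mathfrak B$. Put $\Psi(x)=\ell(\phi(x\,\cdot))$. By \eqref{iwasawa} and \eqref{ell}, the $m$-th term of $\langle T_sp_s(\phi),\xi\rangle$ is
\begin{equation}\label{inv}
c_1\int_{\mathfrak B}|\det a|^s\delta(a)^{-1}\ell\bigl((\phi^a)_m\bigr)\,d^\times b
=c_1\int_{\mathfrak B}|\det a|\int_{a^{-1}N_ma}\Psi(u)\psi_b(u)\,du\,d^\times b .
\end{equation}
The integral of multipliers may be taken outside $\ell$ because, by \S\ref{RS}, it converges together with all its derivatives.

It remains to show that the right side of \eqref{inv} is $\Psi(1)=\langle q_s(\phi),\xi\rangle$. The function $\Psi$ is symmetric, left $K_{m_0}$-invariant and right $K_{m_0}\cap P$-invariant. Let $\Psi'$ be a compactly supported function with these properties. By \eqref{iwasawa} and \eqref{WP}, the right side of \eqref{inv} for $\Psi'$ equals $\int R^1_\sigma(\Psi')\,d\mu=\Psi'(1)$. Apply this to the truncations of $\Psi$ to compact $K$-biinvariant sets.

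To pass to the limit, choose a $K$-biinvariant $\phi_+\in\cS(G')$ with $\phi_+\ge|\phi|$. Then $|\Psi(x)|$ is bounded by the $K$-biinvariant function $\int\phi_+(xg)|\xi(\ch g)|\,dg$. Averaging this over $KxK$ and using the first and third estimates gives
\[
|\Psi(x)|\ll\vol(KxK)^{-1}\,\Xi(x)^{-1}\varsigma(x)^j\ll\Xi(x)\varsigma(x)^j .
\]
By the second estimate, $\int_{a^{-1}N_ma}|\Psi|\ll\varsigma(a)^{2j}$. This is integrable against $|\det a|\,d^\times b$ on $\mathfrak B$, so dominated convergence applies.
\end{proof}

\begin{rem}
For $n=2$, write $\ch g=\lambda^2-x_1\lambda+x_2$. By \eqref{kernel}, the density of $T\kappa$ with respect to $dx_1\,d^\times x_2$ is
\[
|x_2|^{-(s+1)/2}\int\kappa(t,-x_2/t)\,\psi(-x_1/t)\,|t|^{s-1}dt .
\]
Up to sign conventions, this is the operator of \cite{S21} for the $L$-value $L(\mathrm{Ad},s)$.

For $n=3$, write $\ch g=c(\lambda)=\lambda^3-x_1\lambda^2+x_2\lambda-x_3$. For $g=uwt$ and $v=t_1u_{12}$ we have
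\[
|\Delta(g)|=|t_1t_2v|,\qquad u_{13}=\frac{x_1-t_2}{t_1},\qquad u_{23}=-\frac{c(t_2)}{vt_2^2}.
\]
So the density of $T\kappa$ with respect to $dx_1\,dx_2\,d^\times x_3$ is
\[
|x_3|^{-s-1}\iint\left[\int\kappa\Bigl(t_1,t_2,\frac{-x_3}{t_1t_2}\Bigr)\psi\Bigl(\frac{-v}{t_1}\Bigr)|t_1|^sdt_1\right]\psi\Bigl(\frac{c(t_2)}{vt_2^2}\Bigr)|v|^{s-2}|t_2|^{s-1}dv\,dt_2 .
\]
The inner integral is a Fourier transform in $t_1^{-1}$. The outer one is a Fourier transform of distributions in the variables $-v^{-1}$ and $(vt_2)^{-1}$, which are dual to $x_1$ and $x_2$. With $s=4$, this is the analogue for $E_6/F_4$ of the formula of \cite{LW} for $F_4/\mathrm{Spin}_9$.
\end{rem}

\section{Local $L$-factor and fundamental lemma}\label{s7}

Let $s=s_X$ and $f_0=1_{X(\cO)}$. Define $\mathcal L_s\in\cC(G')$ by
\[
\sigma(\mathcal L_s)=L(s,\sigma\times\sigma^\vee)\,\sigma(1_K).
\]
For unramified $\sigma$, the space $I(\sigma)^{K_G}$ is a line. Let $h\mapsto h'$ be the homomorphism between the spherical Hecke algebras of $G$ and $G'$ for which $h$ acts on $I(\sigma)^{K_G}$ and $h'$ acts on $\sigma^K$ by the same scalar.

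We have $\CT f_0=1_K$. The image of $f_0$ in $I(\sigma)$ is thus the $K_G$-fixed vector with value $\sigma(1_K)$ at the identity. Hence $\CT(h*f_0)=h'*1_K$, and so
\[
\rho(h*f_0)=\frac{c_s}{c_1}\,h'*1_K .
\]
Let $W_0$ be the spherical Whittaker function with $W_0(1)=1$. The unramified Rankin--Selberg computation \cite{JS} reads
\[
\langle W_0,W_0\rangle_s=\frac{L(s,\sigma\times\sigma^\vee)}{\zeta(ns)}\prod_{i=1}^{n-1}\zeta(i)^{-1}.
\]
By definition, $R^s_\sigma(h'*1_K)=\langle W_0,W_0\rangle_s\,\cJ_\sigma(h'*1_K)$. Since $c_s/c_1=\prod_{i<n}\zeta(i)/\zeta(is)$, we obtain
\[
\cB_\sigma(h*f_0)=\prod_{i=1}^n\zeta(is)^{-1}\cdot\cJ_\sigma(h'*\mathcal L_s).
\]
For ramified $\sigma$ both sides vanish. With Lemma \ref{kloos} and Theorem \ref{main}, this proves the following.

\begin{thm}\label{FL}
For every $h$ in the spherical Hecke algebra of $G$, the Kloosterman integral of $h'*\mathcal L_{s_X}$ lies in $\cK_X$, and
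\[
T\bigl(\kappa_{h'*\mathcal L_{s_X}}\bigr)=\prod_{i=1}^n\zeta(is_X)\cdot\bigl(h*1_{X(\cO)}\bigr)^\natural .
\]
\end{thm}

\begin{rem}
Since $\cJ_\sigma(1_K)=L(1,\sigma\times\sigma^\vee)^{-1}$, the Plancherel density of the basic function is
\[
\cB_\sigma(f_0)=\prod_{i=1}^n\zeta(is_X)^{-1}\cdot\frac{L(s_X,\sigma\times\sigma^\vee)}{L(1,\sigma\times\sigma^\vee)} .
\]
In case (C) this density goes back to Hironaka and Sato \cite{HS}. For the general unramified theory, see \cite{S13}.
\end{rem}

\begin{thebibliography}{KMRT}
\bibitem[AGS]{AGS} A. Aizenbud, D. Gourevitch, E. Sayag, \emph{$\mathfrak z$-finite distributions on $p$-adic groups}, Adv. Math. 285 (2015).
\bibitem[Ba]{Ba} E. M. Baruch, \emph{Local factors attached to representations of $p$-adic groups and strong multiplicity one}, thesis, Yale University, 1995.
\bibitem[Be]{Be} J. Bernstein, \emph{$P$-invariant distributions on $\GL(N)$ and the classification of unitary representations of $\GL(N)$}, in Lecture Notes in Math. 1041 (1984).
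\bibitem[BP]{BP} R. Beuzart-Plessis, \emph{A local trace formula for the Gan--Gross--Prasad conjecture for unitary groups: the archimedean case}, Ast\'erisque 418 (2020).
\bibitem[DE]{DE} I. Dumitriu, A. Edelman, \emph{Matrix models for beta ensembles}, J. Math. Phys. 43 (2002).
\bibitem[FLO]{FLO} B. Feigon, E. Lapid, O. Offen, \emph{On representations distinguished by unitary groups}, Publ. Math. IH\'ES 115 (2012).
\bibitem[GG]{GG} W. T. Gan, R. Gomez, \emph{A conjecture of Sakellaridis--Venkatesh on the unitary spectrum of spherical varieties}, in Progr. Math. 257 (2014).
\bibitem[GW]{GW} W. T. Gan, X. Wan, \emph{Relative character identities and theta correspondence}, in Relative Trace Formulas, Springer, 2021.
\bibitem[GJ]{GJ} R. Godement, H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. 260 (1972).
\bibitem[HS]{HS} Y. Hironaka, F. Sato, \emph{Spherical functions and local densities of alternating forms}, Amer. J. Math. 110 (1988).
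\bibitem[JPSS]{JPSS} H. Jacquet, I. Piatetski-Shapiro, J. Shalika, \emph{Automorphic forms on $\GL(3)$, I}, Ann. of Math. 109 (1979).
\bibitem[JR]{JR} H. Jacquet, S. Rallis, \emph{Symplectic periods}, J. Reine Angew. Math. 423 (1992).
\bibitem[JS]{JS} H. Jacquet, J. Shalika, \emph{On Euler products and the classification of automorphic representations, I, II}, Amer. J. Math. 103 (1981).
\bibitem[JZ]{JZ} H. Jacquet, D. Zagier, \emph{Eisenstein series and the Selberg trace formula, II}, Trans. Amer. Math. Soc. 300 (1987).
\bibitem[Ka]{Ka} D. Kazhdan, \emph{Cuspidal geometry of $p$-adic groups}, J. Analyse Math. 47 (1986).
\bibitem[KL]{KL} A. Knightly, C. Li, \emph{Simple supercuspidal representations of $\GL(n)$}, Taiwanese J. Math. 19 (2015).
\bibitem[KMRT]{KMRT} M.-A. Knus, A. Merkurjev, M. Rost, J.-P. Tignol, \emph{The book of involutions}, Amer. Math. Soc., 1998.
\bibitem[LM]{LM} E. Lapid, Z. Mao, \emph{A conjecture on Whittaker--Fourier coefficients of cusp forms}, J. Number Theory 146 (2015).
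\bibitem[LO]{LO} E. Lapid, O. Offen, \emph{Explicit Plancherel formula for the space of symplectic forms}, arXiv:1909.11971.
\bibitem[LW]{LW} N. H. Le, B. P. J. Wang, \emph{Transfer using Fourier transform and minimal representation of $E_7$}, arXiv preprint, July 2025.
\bibitem[Li]{Li} Z. Li, \emph{Fundamental lemma for rank one spherical varieties of classical types}, arXiv:2511.05377.
\bibitem[MP]{MP} A. Moy, G. Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. 116 (1994).
\bibitem[S13]{S13} Y. Sakellaridis, \emph{Spherical functions on spherical varieties}, Amer. J. Math. 135 (2013).
\bibitem[S21]{S21} Y. Sakellaridis, \emph{Functorial transfer between relative trace formulas in rank 1}, Duke Math. J. 170 (2021).
\bibitem[S22]{S22} Y. Sakellaridis, \emph{Transfer operators and Hankel transforms between relative trace formulas, II: Rankin--Selberg theory}, arXiv:1805.04640.
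\bibitem[SV]{SV} Y. Sakellaridis, A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).
\bibitem[SW]{SW} Y. Sakellaridis, \emph{Comparison of the trace formula with the Kuznetsov formula of $\GL(n)$, and separation of the residual spectrum}, lecture at the Fields Institute on joint work with C. Wan.
\bibitem[Wa]{Wa} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003).
\end{thebibliography}

\end{document}
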